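\documentclass[a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,esint}

\def\R{{\mathbb{R}}}
\def\Z{{\mathbb{Z}}}
\def\T{{\mathbb{T}}}
\def\G{{\mathcal{G}}}
\def\cC{{\mathcal{C}}}
\DeclareMathOperator*{\avg}{avg}

\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\title{The scaling limit of the Green function\\ in a log-correlated medium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the elliptic Green function for conductances $\exp(\gamma h)$ on a large discrete torus of
dimension $d\ge2$. Here $h$ is a log-correlated Gaussian field, for instance the planar Gaussian free
field. All scales contribute equally to such a medium, and it does not homogenize. We prove that for
small $\gamma$ the Green function, multiplied by one deterministic constant, converges in probability
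to a {\it random} limit. The limit is a function of the continuum field and does not depend on the
microscopic details of the model. This constructs the operator $-\nabla\cdot e^{\gamma h}\nabla$.
For $d=2$ the constant can be omitted, while for $d\ge3$ it grows with an anomalous exponent. We also
show that the annealed estimate of Marahrens and Otto on the mixed second derivatives of the Green
function persists, with a loss in the exponent that vanishes with $\gamma$.
\end{abstract}

\section*{Outline}

Section~\ref{sec:not} fixes the notation. Section~\ref{sec:main} describes the ensembles and states
the scaling limit and the annealed estimate. Section~\ref{sec:hom} contains the quantitative result
behind the scaling limit, and its consequences for the effective conductivity and the random walk.
Earlier work is discussed in Section~\ref{sec:earlier}. In Section~\ref{sec:fields} we show that the
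planar free field satisfies our assumption, and we split the medium into independent layers.
Section~\ref{sec:ingr} presents the ingredients of the argument. The proofs are collected in
Section~\ref{sec:proofs}.

\section{Discrete elliptic equations}\label{sec:not}

Let $d\ge2$, $\T_N=(\Z/N\Z)^d$ and $\T=(\R/\Z)^d$. A \emph{coefficient field} $a$ is a positive
function on the edges of $\T_N$ or $\Z^d$. We write $\nabla u([x,x+e_i])=u(x+e_i)-u(x)$ and denote the
adjoint of $\nabla$ by $\nabla^*$. The Green function on $\T_N$ is the solution with zero mean of
\[
 \nabla^*a\nabla G(\cdot,y)=\delta(\cdot-y)-N^{-d}.
\]
Its mixed second derivative along the edges $e,e'$ is $\nabla\nabla G(e,e')$. We regard functions on
$\T_N$ as functions on $\T$ that are constant on cells of side $1/N$. Then $N^{d-2}G$ is the kernel of
an operator on $L^2(\T)$, which we call $\G_N(a)$. For a continuous function $a>0$ on $\T$, we write
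$\G(a)$ for the inverse of $-\nabla\cdot a\nabla$ on functions of zero mean, extended by zero on
constants. The operator norm on $L^2(\T)$ is $\|\cdot\|$.

Expectations are denoted by $\langle\cdot\rangle$, and $\|Y\|_p=\langle|Y|^p\rangle^{1/p}$. A random
field on $\Z^d$ is \emph{invariant} if its law is preserved by translations and by the symmetries of the
cube. The homogenized coefficient of an invariant ergodic coefficient field is a number $\bar a$. Its
definition is recalled in \eqref{abar}.

\section{Assumptions on the ensemble and main result}\label{sec:main}

\begin{definition}\label{D1}{\rm [Logarithmic field].}
A logarithmic field with constant $K$ is specified by a number $v\in[0,K]$ and a measurable family
$(C_t)_{t\ge1}$ of functions on $\Z^d$ with the symmetries of the cube, such that
\begin{equation}\label{Ct}
 C_t(x)=0\ \text{ for }|x|\ge t,\qquad
 0\le\hat C_t(\theta)\le\frac{Kt^d}{(1+t|\theta|)^{d+5}}\ \text{ for }\theta\in[-\pi,\pi]^d.
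\end{equation}
We also require that $t^{-d}\hat C_t(\theta/t)\to\hat\cC(\theta)$ pointwise as $t\to\infty$, where the
\emph{profile} $\cC$ is a radial function on $\R^d$ with $\cC(0)=1$. The field $h_N$ is the centered
stationary Gaussian field on $\T_N$ with zero spatial mean whose spectral density at the nonzero
frequencies is $v+\int_1^\infty\hat C_t\frac{dt}t$.
\end{definition}

For $d=2$, the Gaussian free field with covariance $2\pi(\nabla^*\nabla)^{-1}$ is of this form, see
Lemma~\ref{Lgff}. In every dimension one may take $C_t(x)=\cC(x/t)$, where $\cC$ is smooth, radial,
positive definite and supported in the unit ball. In all cases $h_N$ converges in law to the same
limit. This is the Gaussian distribution $h$ on $\T$ with zero mean and spectral density
$(2\pi)^d|S^{d-1}|^{-1}|\theta|^{-d}$, whose covariance is $\log\frac1{|x-y|}+O(1)$.

Fix $\lambda\in(0,1]$. Let $b(e)\in[\lambda,1]$ be i.\,i.\,d.\ and independent of $h_N$; the choice
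$b\equiv1$ is allowed. Our ensemble is
\begin{equation}\label{model}
 a^N([x,y])=b([x,y])\exp\Big(\gamma\,\frac{h_N(x)+h_N(y)}2\Big).
\end{equation}
Let $\bar a^N$ be the homogenized coefficient of the ensemble on $\Z^d$ that is given by the same
formula, with a Gaussian field of covariance $v\delta+\int_1^NC_t\frac{dt}t$. Our main result is the
following.

\begin{theorem}\label{T1}
There is $\gamma_0=\gamma_0(d,\lambda,K)>0$ such that for $0<\gamma\le\gamma_0$ there is a compact
operator $\G_\gamma(h)$ on $L^2(\T)$, depending measurably on $h$, with the following properties.
\begin{itemize}
\item[(i)] In any coupling in which each Fourier coefficient of $h_N$ converges in probability to that
of $h$,
\[
 \big\|\bar a^N\G_N(a^N)-\G_\gamma(h)\big\|\to0\quad\text{in probability as }N\to\infty.
\]
\item[(ii)] The map $\G_\gamma$ depends on the law of $b$, on $v$ and on $(C_t)$ only through the
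profile. A change of profile multiplies it by a deterministic constant.
\item[(iii)] Almost surely, $\G_\gamma(h)$ is positive definite on functions of zero mean. It is not a
random multiple of a deterministic operator.
\end{itemize}
\end{theorem}

By (iii), the inverse of $\G_\gamma(h)$ is a self-adjoint operator with discrete spectrum. It gives a
meaning to $-\nabla\cdot e^{\gamma h}\nabla$, see \eqref{contrate} below. For $d=2$ the constants
$\bar a^N$ converge, by Corollary~\ref{C1}. So for conductances driven by the planar free field, {\it
the Green function converges without any normalization}.

The next result is the counterpart of the estimate on $\nabla\nabla G$ in \cite[Theorem~1]{MO}.

\begin{theorem}\label{T2}
For all $1\le q<\infty$ and $\beta>0$ there are $\gamma_1>0$ and $C$, depending only on
$d,\lambda,K,q,\beta$, such that for $\gamma\le\gamma_1$, all $N$ and all edges $e,e'$ of $\T_N$,
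\[
 \Big\langle\Big|\sqrt{a^N(e)a^N(e')}\,\nabla\nabla G(e,e')\Big|^q\Big\rangle^{\frac1q}
 \le C\,(\operatorname{dist}(e,e')+1)^{-d+\beta}.
\]
\end{theorem}

These theorems are proved in Subsections~\ref{ss:T1} and~\ref{ss:T2}.

\section{Homogenization error}\label{sec:hom}

The medium has no separation of scales, but its small scales can still be homogenized. Let
$1\le s\le N$. Write $h_N$ as the sum of two independent fields, one of which, $h_N^s$, has spectral
density $\int_s^\infty\hat C_t\frac{dt}t$ at the nonzero frequencies. Define $a^{s,N}$ by \eqref{model}
with $h_N^s$ in place of $h_N$ and with $b\equiv1$. Let $\bar a^{s,N}$ be the homogenized coefficient
for the covariance $\int_s^NC_t\frac{dt}t$ and $b\equiv1$. In $\bar a^N$ and $\bar a^{s,N}$ we allow
$N$ to be real.

\begin{theorem}\label{T3}
There are $\alpha>0$ and $C$, depending only on $d,\lambda,K$, such that for $\gamma\le\gamma_0$ and
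$1\le s\le N\le N'$,
\begin{align}
 \big\langle\big\|\bar a^N\G_N(a^N)-\bar a^{s,N}\G_N(a^{s,N})\big\|\big\rangle&\le C(s/N)^\alpha,
 \label{T3a}\\
 \Big|\log\frac{\bar a^{N'}}{\bar a^N}-\log\frac{\bar a^{s,N'}}{\bar a^{s,N}}\Big|&\le C(s/N)^\alpha.
 \label{T3b}
\end{align}
\end{theorem}

Thus all the scales below $s$ act on the scale $N$ through a single number, up to an algebraically
small error. This gives a rate in the continuum as well. Let $h^\varepsilon$ be the part of $h$ with
spectral density $\int_\varepsilon^\infty t^d\hat\cC(t\theta)\frac{dt}t$. Let
$\bar a_{\rm c}(\varepsilon,\rho)$ be the homogenized coefficient on $\R^d$ of $e^g$, where $g$ is
centered Gaussian with covariance $\gamma^2\int_\varepsilon^\rho\cC(x/t)\frac{dt}t$. The proof of
Theorem~\ref{T1} yields
\begin{equation}\label{contrate}
 \big\langle\big\|\G_\gamma(h)-\bar a_{\rm c}(\varepsilon,1)\,\G(e^{\gamma h^\varepsilon})\big\|\big\rangle
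 \le C\varepsilon^\alpha.
\end{equation}

\begin{corollary}\label{C1}
For $0<\gamma\le\gamma_0$, the function $N\mapsto\bar a^N$ is regularly varying. Its index $\kappa$
depends only on $d$ and $\gamma$, and
\[
 \kappa=\Big(\frac12-\frac1d\Big)\gamma^2+O(\gamma^4\log^2\gamma)\qquad\text{as }\gamma\to0.
\]
If $d=2$, then $\bar a^N$ converges to a limit in $(0,\infty)$.
\end{corollary}

\begin{corollary}\label{C2}
Consider the random walk on $\T_N/N$ that starts from the uniform distribution and crosses the edge $e$
at rate $N^2a^N(e)/\bar a^N$. In the setting of Theorem~\ref{T1}(i), its quenched finite-dimensional
distributions converge in probability. The limit is the reversible Markov process on $\T$ whose
generator on functions of zero mean is $-\G_\gamma(h)^{-1}$.
\end{corollary}

The time scale of the walk with rates $a^N$ is therefore $N^{2-\kappa+o(1)}$. For $d\ge3$ and small
$\gamma$ it is not diffusive. Theorem~\ref{T3} is proved in Subsection~\ref{ss:T3}, and the corollaries
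in Subsection~\ref{ss:C}.

\section{Relation to earlier work}\label{sec:earlier}

Marahrens and Otto \cite{MO} showed that, under uniform ellipticity and a logarithmic Sobolev
inequality, all moments of $\nabla\nabla G$ decay as they do for constant coefficients. The first moment
is due to Delmotte and Deuschel \cite{DD}. The subsequent theory \cite{AS,AKM,GNO} covers slowly
decaying correlations, log-normal coefficients \cite{CGQ} and high contrast \cite{AK,AKL}. In all these
cases the randomness disappears on large scales. In the ensemble \eqref{model} it does not: the
correlations are scale invariant, and the contrast is a power of $N$.

Diffusion in log-correlated potentials has long been studied in physics, where anomalous exponents were
predicted by renormalization, see \cite{BG}. The leading term of $\kappa$ agrees with Matheron's
conjectured formula for log-normal media \cite{Ma}. For the planar free field and every $\gamma$,
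Biskup, Ding and Goswami \cite{BDG} proved that effective resistances grow subpolynomially, and they
determined the exponents of the return probability and of the exit time. Ding and Wang \cite{DW} proved
tightness of the walk at small $\gamma$ for a regularized version of that model. These works leave open
the existence and uniqueness of a scaling limit, which is the subject of Theorem~\ref{T1}. For shortest
paths in the same planar medium, the corresponding steps are the tightness theorem \cite{DDDF} and the
uniqueness theorem \cite{GM} for the Liouville quantum gravity metric.

The closest methods are those developed for incompressible drifts with critical or self-similar
correlations, by Chatzigeorgiou, Morfe, Otto and Wang \cite{CMOW} and by Armstrong, Bou-Rabee and Kuusi
\cite{ABK1,ABK2}. The idea of homogenizing one scale at a time is taken from there. Coarse-grained
ellipticity is due to Armstrong and Kuusi \cite{AK}. Lemmas~\ref{Lms}--\ref{Lharm} are qualitative
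lattice versions of arguments in \cite{AK,AKM}, and we include their proofs for completeness. Such an
induction keeps the operator \emph{close} to a multiple of the Laplacian on each scale, with an error
that does not decay. To obtain a limit one must show that two media which differ on small scales
approach each other. This is the content of Proposition~\ref{P2}, the new ingredient of the paper.

Our results are restricted to small $\gamma$ and to the torus. We do not prove convergence of the walk
in path space.

\section{Logarithmic fields}\label{sec:fields}

The following is a consequence of Bauerschmidt's finite range decomposition \cite{B}.

\begin{lemma}\label{Lgff}
For $d=2$, the Gaussian field on $\T_N$ with covariance $2\pi(\nabla^*\nabla)^{-1}$ is a logarithmic
field.
\end{lemma}

From now on we regard the lattice as the union of its edges, so that a field on edges is a piecewise
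constant function. Distances in the definitions below refer to the maximum norm. For a function $g$ on
the part of the edges inside a set $U$, put
\[
 [g]_U=\sup_{x,y\in U}\frac{|g(x)-g(y)|}{1+|x-y|},\qquad |g|_{U,\ell}=\sup_U|g|+\ell\,[g]_U.
\]
A random field has \emph{range} $r$ if its restrictions to sets at distance greater than $r$ are
independent.

\begin{definition}\label{D2}{\rm [Admissible layers].}
Let $L$ be a power of $3$ and let $\sigma>0$. Independent invariant edge fields $g_0,g_1,\dots$,
finitely many of them nonzero, are \emph{admissible} if $g_j$ has range $3L^j$ and
\begin{equation}\label{size}
 \big\langle e^{\Gamma_j(x)/\sigma}\big\rangle\le2,\qquad\text{where }\
 \Gamma_j(x)=|g_j|_{x+[-4L^j,4L^j]^d,\,L^j}.
\end{equation}
For $j=0$, the bound \eqref{size} is only required after subtracting from $g_0$ a field bounded by
$\log\frac1\lambda$. We write $a_n=\exp(g_0+\dots+g_n)$, and $\bar a_n$ for its homogenized
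coefficient.
\end{definition}

Let $L^{n-1}<N\le L^n$. The \emph{layers of the model} are defined by splitting $\log a$ according to
the scale $t$. The layer $g_0$ consists of $\log b$ and the white noise of variance $v$. For
$1\le j\le n$, the layer $g_j$ carries the scales $L^{j-1}<t\le\min(L^j,N)$. Each layer has a
\emph{periodic version} on $\T_N$, obtained by periodizing the covariance. On $\T_N$ there is one more
field $g_{n+1}$, which carries the nonzero frequencies of the scales $t>N$.

\begin{lemma}\label{Ladm}
If $\gamma$ is small enough in terms of $d,K,L,\sigma$, then the layers of the model are admissible.
Their periodic versions and $g_{n+1}$ satisfy \eqref{size}. All this remains true if $g_0$ and the
covariances $C_t$ are multiplied by arbitrary factors in $[0,1]$.
\end{lemma}

Both lemmas are proved in Subsection~\ref{ss:fields}.

\section{Main ingredients of the proof}\label{sec:ingr}

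We extend functions $u$ continuously along the edges. On an edge parallel to $e_i$, the gradient
$\nabla u$ is the vector $(\partial_iu)e_i$, and integrals refer to arc length. Harmonic functions are
linear on each edge, so this does not change the problem. It makes the Leibniz rule exact.

A \emph{cube} is a set $Q=x_Q+[-\frac\ell2,\frac\ell2]^d$ with $x_Q\in\Z^d$ and $\ell$ odd. We write
$\fint_Q=\ell^{-d}\int_Q$, and $rQ$ for the concentric dilate. The cube is \emph{triadic} if $\ell$ is
a power of $3$. Its \emph{descendants} of depth $j$ are then obtained by trisecting $j$ times. A
function is \emph{$a$-harmonic} in $Q$ if $\int_Qa\nabla u\cdot\nabla\zeta=0$ for all $\zeta$ vanishing
on $\partial Q$. We set $\|u\|_Q^2=\fint_Qa|\nabla u|^2$ and define symmetric matrices by
\[
 \xi\cdot A(Q)\xi=\min_{w=\xi\cdot x\text{ on }\partial Q}\|w\|_Q^2,\qquad
 \xi\cdot B(Q)\xi=\max_v\Big(2\xi\cdot\fint_Q\nabla v-\|v\|_Q^2\Big).
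\]
The optimizers $w_{Q,\xi}$ and $v_{Q,\xi}$ are $a$-harmonic. Their first variations give
\begin{gather}
 \fint_Q\nabla w_{Q,\xi}=\fint_Qa\nabla v_{Q,\xi}=\xi,\quad
 \fint_Qa\nabla w_{Q,\xi}=A(Q)\xi,\quad \fint_Q\nabla v_{Q,\xi}=B(Q)\xi,\label{F1}\\
 \Big|\fint_Q\nabla u\Big|^2\le|B(Q)|\,\|u\|_Q^2,\qquad
 \Big|\fint_Qa\nabla v\Big|^2\le|A(Q)|\,\|v\|_Q^2,\label{F2}\\
 \|w_{Q,\xi}-v_{Q,\xi}\|_Q^2=\xi\cdot(A(Q)+B(Q)-2)\xi,\label{F3}
\end{gather}
for all $u$ and all $a$-harmonic $v$. Moreover $A\ge B^{-1}$. Both matrices are subadditive: each is at
most its average over a partition of $Q$ into equal cubes. For an invariant field,
$\langle A(Q)\rangle$ and $\langle B(Q)\rangle$ are scalars, and
\begin{equation}\label{abar}
 \bar a:=\inf_Q\langle A(Q)\rangle\qquad\text{satisfies}\qquad
 \langle B(Q)\rangle^{-1}\le\bar a\le\langle A(Q)\rangle\quad\text{for every }Q.
\end{equation}
(For the lower bound, compare cubes of sides $\ell$ and $\ell'$ with one of side $\ell\ell'$.)

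The ellipticity ratio is replaced by the following quantity. Put $Z(R)=\max(|A(R)|,|B(R)|)$, except
that $Z(R)=\sup_R\max(a,1/a)$ for unit cubes. For triadic $Q$, let
\[
 X(Q;a)=\max\big\{3^{-j/4}Z(R):\ j\ge0,\ R\text{ a descendant of $Q$ of depth }j\big\}\ \ge1.
\]
From now on, $C$ denotes constants that depend only on $d$ and $\lambda$.

\begin{lemma}\label{Lms}
Let $Q$ be triadic with side $\ell$, and let $X=X(Q;a)$. Let $v$ be $a$-harmonic in $Q$, let $u$ be
arbitrary with average $(u)_Q$ over the vertices, and let $F$ be a vector field with
$|F|_{Q,\ell}\le1$. Then
\begin{gather}
 \Big|\fint_QF\cdot\nabla u\Big|\le CX^{\frac12}\|u\|_Q,\qquad
 \Big|\fint_QF\cdot a\nabla v\Big|\le CX^{\frac12}\|v\|_Q,\label{ms1}\\
 \ell^{-d}\sum_{\text{unit cubes }R\subset Q}\ \sup_R|u-(u)_Q|^2\le C\ell^2X\|u\|_Q^2,\label{ms2}\\
 \Big|\fint_Q(u-(u)_Q)\,F\cdot a\nabla v\Big|\le C\ell X\|u\|_Q\|v\|_Q.\label{ms3}
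\end{gather}
If $u=0$ on $\partial Q$, then $(u)_Q$ may be omitted in \eqref{ms2}.
\end{lemma}

The next two lemmas say that homogenization is uniform among media with bounded $X$.

\begin{lemma}\label{Lunif}
For all $\Lambda,\eta>0$ there is a power of three $M=M(d,\Lambda,\eta)$ with the following property.
Let $Q$ be triadic with side $\ell$. Let $a$ be invariant, with range $3\ell$ and
$\|X(Q;a)\|_{8d}\le\Lambda$. Then $\langle A(MQ)\rangle\langle B(MQ)\rangle\le1+\frac\eta2$.
\end{lemma}

\begin{lemma}\label{Lharm}
For every $\delta>0$ there is $\eta\in(0,\delta^2]$ with the following property. Let $Q$ be triadic
with side $\ell$ and $X(Q;a)\le2$. Suppose that $3^{-j}\le\eta$, and that $A(R),B(R)\le1+\eta$ for all
descendants $R$ of depth $j$. Then for every $a$-harmonic $u$ with $\|u\|_Q\le1$ there is a vector
field $\xi$ with $|\xi|_{\frac34Q,\ell}\le C$ such that
\[
 3^{-jd}\sum_{R\subset\frac34Q\text{ of depth }j}\|u-w_{R,\xi(x_R)}\|_R^2\le\delta^2.
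\]
\end{lemma}

\paragraph{Choice of parameters.}
Let $\nu\ge1$ be an integer; $\nu=1$ suffices except in Theorem~\ref{T2}. We first choose $\delta$
small. Then we take $\eta$ from Lemma~\ref{Lharm}, and $M$ from Lemma~\ref{Lunif} with
$\Lambda=4\lambda^{-2}$. Next we choose a large power of three $T$, and set
\[
 L=T^{4\nu},\qquad p=20d\log L.
\]
Finally we choose $\sigma$ small. Constants $C_L$ may depend on all parameters except $\sigma$. Since
$L^{d/p}\le1.1$, we have
\begin{equation}\label{max}
 \big\|\max_{i\in I}|Y_i|\big\|_p\le C\,(1.1)^j\max_{i\in I}\|Y_i\|_p\qquad\text{if }\#I\le CL^{dj},
\end{equation}
and likewise with $2p$. We often use this without mention.

Consider admissible layers. An \emph{$n$-cube} is a cube of side $L^n$. For such a cube, and for a
random variable $Y$, put
\[
 X_n(Q)=X(Q;a_n/\bar a_n),\qquad \|Y\|_{p,n}=\sup_{n\text{-cubes }Q}\|YX_n(Q)\|_p\ \ge\|Y\|_p.
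\]
We call an $(n+1)$-cube $Q$ \emph{good} if the following holds for the coefficient $a_n/\bar a_n$:
\begin{itemize}
\item $X_n(Q')\le T^{1/2}$ for all descendants $Q'$ of $3Q$ of side $L^n$;
\item $A(R),B(R)\le1+\eta$ for all descendants $R$ of $3Q$ of side $TL^n$.
\end{itemize}
By subadditivity, the second bound then holds for all larger descendants too. Also
$X(R;a_n/\bar a_n)\le2$ for all descendants $R$ of side at least $T^3L^n$.

\begin{proposition}\label{P1}
For all $n$ we have $\|X_n(Q)\|_{2p}\le\Lambda$ and $\frac12\le\bar a_{n+1}/\bar a_n\le2$. Let $Q'$ be
an $n$-cube. Let $Y$ be independent of the collection consisting of $g_{n+1}$ and the values of
$g_0,\dots,g_n$ at distance greater than $3L^n$ from $3Q'$. Then for every $(n+1)$-cube $Q$,
\begin{align}
 \|Y1_{\{Q\text{ not good}\}}\|_p&\le CT^{-1/2}\|Y\|_{p,n},\label{dec1}\\
 \|Y\|_{p,n+1}&\le C\|Y\|_p+CT^{-1}\|Y\|_{p,n}.\label{dec2}
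\end{align}
\end{proposition}

The same exponent $p$ appears on both sides of \eqref{dec1} and \eqref{dec2}. This is what allows us to
iterate over arbitrarily many scales.

As in \cite{MO}, we now differentiate with respect to the coefficients. If $a$ is replaced by
$e^{tk}a$, and $u=G\varphi$, then
\begin{equation}\label{sens}
 \partial_t\sum_x\varphi\,G\varphi=-\int k\,a|\nabla u|^2.
\end{equation}
A concentration inequality would control the fluctuations of this expression. We also need its mean. We
show that a small-scale field $k$, when integrated against the energy of \emph{any} harmonic function,
may be replaced by one and the same constant.

An edge field $k$ is a \emph{perturbation of level $m$} if $(k,g_0,\dots,g_m)$ is invariant, has range
$3L^m$ and is independent of the later layers, and if $\mathsf k:=\|\sup_{3Q}|k|\|_{2p}$ is finite for
an $m$-cube $Q$. For a cube $Q$ of side $\ell$, a coefficient field $a$ and $c\in\R$, define
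\[
 Y(Q;a,c)=\sup_{\psi,f,u}\Big|\fint_{3Q}\psi\,(k-c)\,e^fa\,\nabla u\cdot\nabla u\Big|.
\]
Here $\psi,f,u$ are \emph{complex} and the dot product is bilinear. The function $\psi$ vanishes
outside $2Q$ and satisfies $|\psi|_{3Q,\ell}\le1$. The edge field $f$ satisfies
$|f|_{3Q,\ell}\le\delta$. The function $u$ is $e^fa$-harmonic in $3Q$, with
$\fint_{3Q}a|\nabla u|^2\le1$. The field $f$ stands for the larger scales. Allowing it to be complex
lets us freeze them by means of the Schwarz lemma.

\begin{proposition}\label{P2}
Let $k$ be a perturbation of level $m$. There are numbers $c_m=0,c_{m+1},\dots$ converging to some $c$,
where $c_{n+1}$ depends only on the law of $(k,g_0,\dots,g_n)$, such that for $n\ge m$ and every
$n$-cube $Q$,
\[
 |c-c_n|+\|Y(Q;a,c)\|_p\le C_L\,\mathsf k\,2^{-(n-m)}.
\]
Here $a=a_n\exp\sum_{i>n}g_i'$. The finitely many fields $g_i'$ need only satisfy \eqref{size} and be
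independent of each other and of $(k,g_0,\dots,g_n)$.
\end{proposition}

The constant $c$ is the logarithmic derivative of the homogenized coefficient.

\begin{proposition}\label{P3}
For $t\in[0,1]$, let $a_n(t)=e^{tk}a_n(0)$ be generated by admissible layers that vanish beyond the
$n$-th. Let $k$ be a perturbation of level $m\le n$ for each $t$, with constant $c(t)$ in
Proposition~\ref{P2}. Assume that these fields are local functions of $b$ and of finite range Gaussian
fields, so that they have periodic versions. Then
\begin{equation}\label{P3a}
 \log\bar a_n(t)-\log\bar a_n(0)=\int_0^tc(t')\,dt'.
\end{equation}
Let $L^{n-1}<N\le L^n$. Let $a(t)$ be the periodic version of $a_n(t)$ on $\T_N$, multiplied by
$e^{g_{n+1}}$ for an independent field $g_{n+1}$. If the periodic layers and $g_{n+1}$ satisfy
\eqref{size}, then $\langle\|\bar a_n(t)\G_N(a(t))\|\rangle\le C_L$ and
\begin{equation}\label{P3b}
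 \big\langle\big\|\bar a_n(1)\G_N(a(1))-\bar a_n(0)\G_N(a(0))\big\|\big\rangle
 \le C_L(1+\mathsf k)\,(0.9)^{n-m}.
\end{equation}
\end{proposition}

Theorem~\ref{T3} follows by switching off the layers one at a time. The lattice is then compared with
the continuum only for coefficients that vary slowly on the scale of the mesh.

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Lemmas \ref{Lgff} and \ref{Ladm}}\label{ss:fields}

{\sc Proof of Lemma \ref{Lgff}.}
We follow \cite{B}. Let $\phi\ge0$ be an even Schwartz function on $\R$, with $\hat\phi$ supported in
$(-1,1)$ and $\int_0^\infty r\phi(r)dr=\pi$. Define $\omega\in[0,\pi]$ by
$2\cos\omega=\cos\theta_1+\cos\theta_2$, and for $t>0$ set
\[
 \hat C_t(\theta)=t^2\sum_{j\in\Z}\phi\big(t(\omega-2\pi j)\big).
\]
By Poisson summation this is a polynomial in $\cos\omega$ of degree less than $t$. Hence $C_t(x)=0$ for
$|x|\ge t$. For $t\le1$ it is a constant multiple of $t$, so these scales contribute a finite constant
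$v$. Since $\omega$ is comparable to $|\theta|$, we obtain \eqref{Ct}. The profile is given by
$\hat\cC(\theta)=\phi(|\theta|/\sqrt2)$, and $\cC(0)=1$. Finally,
\[
 \int_0^\infty\hat C_t\frac{dt}t=\sum_j\frac\pi{(\omega-2\pi j)^2}=\frac\pi{2-2\cos\omega}
 =\frac{2\pi}{4-2\cos\theta_1-2\cos\theta_2}.
\]

\medskip
{\sc Proof of Lemma \ref{Ladm}.}
Let $\tilde h$ be the Gaussian field underlying the $j$-th layer, on $\Z^d$ or on $\T_N$. Integrating
or summing \eqref{Ct} gives $\langle|\nabla^i\tilde h|^2\rangle\le C(d,K,L)L^{-2ij}$ for $i=0,1,2$.
Thus $\tilde h$ and $L^j\nabla\tilde h$ have bounded variances, and their increments have standard
deviation at most $C(d,K,L)|x-y|L^{-j}$. By Dudley's bound and Gaussian concentration, their suprema
over a cube of side $11L^j$ have Gaussian tails, with constants depending only on $d,K,L$. The factor
$\gamma$ now gives \eqref{size}. The argument uses only upper bounds on the spectral density.

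\subsection{Proof of Lemmas \ref{Lms}, \ref{Lunif} and \ref{Lharm}}

{\bf Step 1}. Proof of Lemma \ref{Lms}. Let $F_j$ equal $F(x_R)$ on each descendant $R$ of depth $j$,
so that $|F_{j+1}-F_j|\le C3^{-j}$. By \eqref{F2}, $F_{j+1}-F_j$ contributes at most
$C3^{-7j/8}X^{1/2}\|u\|_Q$ to the first integral in \eqref{ms1}. On unit cubes the remainder of $F$ is
at most $C/\ell$, and $a,1/a\le\ell^{1/4}X$. Summing over $j$ gives the first estimate. The second is
proved in the same way.

Let $R$ and $R'=R+re_i$ be adjacent descendants of side $r=3^{-j}\ell$. Integrating along lattice lines
gives $(u)_{R'}-(u)_R=r^{-d}\int_{R\cup R'}\tau\,e_i\cdot\nabla u$, where $\tau$ is a tent-shaped step
function with $|\tau|_{R\cup R',r}\le Cr$. Let $u_j$ equal $(u)_R$ on each descendant of depth $j$.
Since $X(R;a)\le3^{j/4}X$, estimate \eqref{ms1} yields
\begin{equation}\label{uj}
 \Big(\fint_Q|u_{j+1}-u_j|^2\Big)^{\frac12}\le C\ell\,3^{-7j/8}X^{\frac12}\|u\|_Q.
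\end{equation}
The oscillation of $u$ on a unit cube $R$ is at most $C\ell^{1/8}X^{1/2}\|u\|_R$. This proves
\eqref{ms2}. If $u=0$ on $\partial Q$, then $(u)_Q=\fint_Q\tau e_1\cdot\nabla u$ with
$|\tau|_{Q,\ell}\le C\ell$, and \eqref{ms1} applies.

For \eqref{ms3}, we combine \eqref{uj} with \eqref{ms1} on the descendants of depth $j+1$. This shows
that $u_{j+1}-u_j$ contributes at most $C\ell3^{-3j/4}X\|u\|_Q\|v\|_Q$. The remainder on unit cubes
contributes at most $C\ell^{1/4}X\|u\|_Q\|v\|_Q$.

\medskip
{\bf Step 2}. A div-curl lemma. Consider a sequence of coefficient fields on triadic cubes $Q$, with
sides $\ell\to\infty$ and bounded $X(Q;a)$. We identify $Q$ with the unit cube of $\R^d$. We write
$\rightharpoonup$ for convergence of the averages over each fixed descendant to those of an $L^2$
field. Suppose that $\|u\|_Q$ and $\|v\|_Q$ are bounded, that $v$ is $a$-harmonic, and that
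$\nabla u\rightharpoonup F$ and $a\nabla v\rightharpoonup J$. We claim that $F$ is a gradient, that $J$
is divergence free, and that for smooth compactly supported $\psi$,
\begin{equation}\label{divcurl}
 \fint_Q\psi\,a\nabla v\cdot\nabla u\to\int\psi\,J\cdot F.
\end{equation}

Freezing a Lipschitz test field on the descendants of depth $j$ causes an error $O(3^{-7j/8})$, by
\eqref{ms1}. So the integrals of $\nabla u$ and $a\nabla v$ against Lipschitz fields converge, on each
fixed descendant. In particular, $J$ is divergence free. By \eqref{ms2}, $(u-u_j)/\ell$ is
$O(3^{-7j/8})$ in mean square. Hence $(u-(u)_Q)/\ell$ converges in mean square along a subsequence, to
some $\bar u$. Integration by parts gives $F=\nabla\bar u$.

Since $v$ is $a$-harmonic, the left-hand side of \eqref{divcurl} equals
$-\fint_Q(u-(u)_Q)\nabla\psi\cdot a\nabla v$. By \eqref{ms3}, replacing $u$ by $u_j$ causes an error
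$O(3^{-3j/4})$. Letting first $\ell\to\infty$ and then $j\to\infty$, we obtain
$-\int\bar u\nabla\psi\cdot J=\int\psi J\cdot F$.

\medskip
{\bf Step 3}. Proof of Lemma \ref{Lunif}. The numbers $A_l=\langle A(3^lQ)\rangle$ and
$B_l=\langle B(3^lQ)\rangle$ decrease in $l$ and lie in $[1/\Lambda,\Lambda]$. By subadditivity,
\[
 \langle X(3^lQ;a)^{8d}\rangle\le\sum_{j\ge0}3^{jd-2jd}\Lambda^{8d}\le2\Lambda^{8d}.
\]
If the lemma fails, then for each $i$ there is an ensemble with $A_lB_l>1+\frac\eta2$ for all
$l\le i^2$. Choose $l\in[i,i^2]$ with $A_{l-i}-A_l+B_{l-i}-B_l\le2\Lambda/i$. Along a subsequence
$A_l\to A_\infty$ and $B_l\to B_\infty$, where $A_\infty B_\infty>1$.

Let $w,v$ be the optimizers on $3^lQ$ for $\xi=e_1$. Fix a depth $j$, and let $R$ run over the
descendants of that depth. By the first variations,
\[
 \Big\langle\avg_R\big(\|w-w_{R,e_1}\|_R^2+\|v-v_{R,e_1}\|_R^2\big)\Big\rangle
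 =A_{l-j}-A_l+B_{l-j}-B_l\to0.
\]
The matrix $A(R)$ is at most the average of $A$ over the cubes of depth $i$ in $R$. The variance of
this average tends to zero by the finite range, and so does the expectation of the difference. Hence
$A(R)\to A_\infty$ in probability, and likewise $B(R)\to B_\infty$.

We can therefore choose realizations for which $X(3^lQ;a)$ is bounded and all these quantities
converge, for every $j$. By \eqref{F1} and \eqref{F2},
\[
 \nabla w\rightharpoonup e_1,\quad a\nabla w\rightharpoonup A_\infty e_1,\quad
 \nabla v\rightharpoonup B_\infty e_1,\quad a\nabla v\rightharpoonup e_1.
\]
Applying \eqref{divcurl} to $a\nabla w\cdot\nabla v$ in both possible ways gives $A_\infty B_\infty=1$,
a contradiction.

\medskip
{\bf Step 4}. Proof of Lemma \ref{Lharm}. Consider a sequence of counterexamples with $\eta\to0$. By
\eqref{F2}, the fields equal to $\fint_R\nabla u$ on each $R$ have mean square at most $1+\eta$.
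Testing with $w_{R,\xi}-v_{R,\xi}$ and using \eqref{F3} gives
$|\fint_R(a\nabla u-\nabla u)|\le\sqrt{2\eta}\|u\|_R$. So along a subsequence, $\nabla u$ and
$a\nabla u$ have the same limit $\xi$, of $L^2$ norm at most one. By Step 2, $\xi$ is the gradient of a
harmonic function. Hence it obeys the required interior bound. Now
\[
 \|u-v_{R,\xi(x_R)}\|_R^2=\|u\|_R^2-2\xi(x_R)\cdot\fint_R\nabla u+\xi(x_R)\cdot B(R)\xi(x_R).
\]
We multiply by $\psi(x_R)$, where $\psi\ge0$ equals one on $\frac34Q$, and average over $R$. By
\eqref{divcurl}, the result tends to $\int\psi(|\xi|^2-2|\xi|^2+|\xi|^2)=0$. By \eqref{F3} we may
replace $v_{R,\xi(x_R)}$ by $w_{R,\xi(x_R)}$. This is a contradiction.

\subsection{Proof of Proposition \ref{P1}}

{\bf Step 1}. Induction over $n$. For small $\sigma$, \eqref{size} gives
$\|e^{\Gamma_j}\|_{2p}\le1.05$. Hence $\|X(Q;a_0)\|_{2p}\le2/\lambda$ for a unit cube. By \eqref{abar},
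$\|X_0\|_{2p}\le\Lambda$.

Assume $\|X_n\|_{2p}\le\Lambda$, and use the coefficient $a_n/\bar a_n$. Let $Q$ be an $(n+1)$-cube. We
call the descendants of $3Q$ of side $ML^n$ \emph{blocks}. By Lemma~\ref{Lunif} and \eqref{abar},
$\langle A\rangle$ and $\langle B\rangle$ are at most $1+\frac\eta2$ on each block. For a deterministic
family $\mathcal S$ of blocks, put
\[
 \Delta_{\mathcal S}=\Big(\frac MT\Big)^d\max_R\ \max_{D\in\{A,B\}}\
 \Big|\sum_{S\in\mathcal S,\ S\subset R}\big(D(S)-\langle D(S)\rangle\big)\Big|,
\]
where $R$ runs over the descendants of side $TL^n$. The blocks split into $5^d$ independent families.
By the Marcinkiewicz--Zygmund inequality, for large $T$,
\begin{equation}\label{Delta}
 \|\Delta_{\mathcal S}\|_{2p}\le C\sqrt p\,(M/T)^{d/2}\le\eta T^{-1/2}.
\end{equation}
Let $\mathcal S$ consist of all blocks. Subadditivity gives
\[
 X(Q;a_n/\bar a_n)\le1+\tfrac\eta2+\Delta_{\mathcal S}+(T/L)^{1/4}\max_{Q'}X_n(Q'),
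\]
with $Q'$ running over the descendants of side $L^n$. The right-hand side has norm at most $1.1$. Since
$g_{n+1}$ is independent of it, $\|X(Q;a_{n+1}/\bar a_n)\|_{2p}\le1.2$. By \eqref{abar},
$\bar a_{n+1}/\bar a_n$ lies in $[1/1.2,1.2]$. Thus $\|X_{n+1}\|_{2p}\le1.44\le\Lambda$.

\medskip
{\bf Step 2}. Decoupling. Call a cube \emph{near} if it is within distance $3L^n$ of $3Q'$, and
\emph{far} otherwise. Among the descendants of $3Q$, at most $C$ blocks and at most $C$ $n$-cubes are
near. Let $\mathcal S$ consist of the far blocks.

Suppose that $\max X_n\le T^{1/2}$ on $3Q$ and that $\Delta_{\mathcal S}\le\frac\eta4$. The near blocks
then contribute at most $C(M/T)^dT^{1/2}\le\frac\eta4$ to the subadditive bounds on $A(R)$ and $B(R)$,
so $Q$ is good. Hence
\[
 1_{\{Q\text{ not good}\}}\le T^{-1/2}\max X_n+4\Delta_{\mathcal S}/\eta.
\]
Since $\Delta_{\mathcal S}$ is independent of $Y$, \eqref{dec1} follows from \eqref{max} and
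\eqref{Delta}.

Subadditivity also gives
\[
 X_{n+1}(Q)\le2e^{\Gamma_{n+1}(x_Q)}\Big(\max_{Q''\text{ far}}X_n(Q'')
 +L^{-1/4}\sum_{Q''\text{ near}}X_n(Q'')\Big),
\]
where $Q''$ runs over the descendants of $Q$ of side $L^n$. Indeed, in a descendant of side $rL^n$ with
$r\ge1$, a near cube has weight $(r/L)^{1/4}r^{-d}\le L^{-1/4}$. The far cubes and $\Gamma_{n+1}$ are
independent of $Y$. This proves \eqref{dec2}; we use here, as in all applications, that $g_{n+1}$ is
independent of $(Y,g_0,\dots,g_n)$, which is how the hypothesis on $g_{n+1}$ is to be read.

\medskip
For later use we note that for an $n$-cube $Q$ and $j<n$,
\begin{equation}\label{H}
 X_n(Q)\le H_j\max_{Q'}X_j(Q'),\qquad\|H_j\|_{2p}\le8^{n-j}.
\end{equation}
Here $Q'$ runs over the descendants of side $L^j$, and
$H_j=2^{n-j}\max_{Q'}\exp\sum_{j<i\le n}\Gamma_i(x_{Q'})$ depends only on the layers above $j$.

\subsection{Proof of Proposition \ref{P2}}\label{ss:P2}

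For an $n$-cube $Q$ with $n>m$, put $Y_n(Q,c)=Y(Q;a_n,c)$. For an $m$-cube, put
$Y_m(Q,c)=2\sup_{3Q}|k-c|$, which dominates $Y(Q;a,c)$ for every $a$. These variables depend only on
$(k,g_0,\dots,g_n)$ in $3Q$, so \eqref{dec1} and \eqref{dec2} apply to them. They are $2$-Lipschitz in
$c$. Multiplying $a$ by a constant does not change $Y$.

\medskip
{\bf Step 1}. Localization. Let $U$ be a union of cubes from a grid of side $\ell$. Let $g$ be a
complex edge field with $5\ell[g]_U\le\delta$. Let $\psi$ satisfy $|\psi|_{U,\ell}\le1$ and vanish
within distance $3\ell$ of the complement of $U$. We claim that for $u,v$ that are $e^ga$-harmonic in
$U$,
\begin{multline}\label{loc}
 \Big|\int_U\psi(k-c)e^ga\nabla u\cdot\nabla v\Big|\\
 \le C\max_{3Q'\subset U}Y(Q';a,c)
 \Big(\int_U|e^g|a|\nabla u|^2\Big)^{\frac12}\Big(\int_U|e^g|a|\nabla v|^2\Big)^{\frac12},
\end{multline}
where $Q'$ runs over the grid. Indeed, we decompose $\psi$ by a partition of unity subordinate to the
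cubes $2Q'$. On $3Q'$ the field $g$ is a constant plus some $f$ with $|f|_{3Q',\ell}\le\delta$. The
definition of $Y$, polarization and the Cauchy--Schwarz inequality give the claim.

In particular, for a $(j+1)$-cube $Q$ and real $g$ with $[g]_{3Q}\le\delta L^{-j-1}$,
\begin{equation}\label{loc2}
 Y(Q;e^ga,c)\le C\max\{Y(Q';a,c):\ Q'\text{ a $j$-cube of the grid},\ 3Q'\subset3Q\}.
\end{equation}
It is essential that $C$ does not depend on $L$ or $\delta$.

\medskip
{\bf Step 2}. Descent through large values of the layers. Let $a=\exp\sum_ig_i$. In this step we use
only the independence of the layers and \eqref{size}. Call an $l$-cube $Q$ \emph{flat} if
$\sum_{i\ge l}L^{l-i}|g_i|_{3Q,L^i}\le\delta$. For a flat cube with $l>m$, \eqref{loc2} gives
\begin{equation}\label{flat}
 Y(Q;a,c)\le C\max_{Q'}Y_{l-1}(Q',c).
\end{equation}
Here and below, such maxima run over the descendants of $3Q$ of the appropriate side. We claim that for
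an $n$-cube $Q$ with $n>m$,
\begin{equation}\label{descent}
 1_{\{Q\text{ not flat}\}}Y(Q;a,c)\le\sum_{j=m}^{n-1}D_j\max_{Q'}Y_j(Q',c),
 \qquad\|D_j\|_{2p}\le L^{-(n-j)},
\end{equation}
where $D_j$ depends only on the layers above $j$.

Put $W_{j,n}(x)=\sum_{i>j}\min(1,L^{n-i})\Gamma_i(x)$. By independence,
\begin{equation}\label{W}
 \big\langle e^{W_{j,n}(x)/\sigma}\big\rangle\le2^{n-j+1}.
\end{equation}
Suppose that $x$ lies in the triples of non-flat cubes of $r$ different levels in $(j,n]$. Summing the
$r$ violated inequalities gives
\begin{equation}\label{count}
 W_{j,n}(x)\ge\delta r/2.
\end{equation}
Starting from a non-flat $Q$, apply \eqref{loc2} with $g=0$ repeatedly, each time passing to a cube
that attains the maximum. Stop on reaching a flat cube of some level $j+1>m$, and then apply
\eqref{flat}; otherwise stop at the level $j=m$. In both cases we have passed at least $(n-j)/2$
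non-flat levels. So we may take for $D_j$ the number $C^{n-j}$ times the indicator of
$\{\max_{Q'}W_{j,n}(x_{Q'})\ge\delta(n-j)/4\}$. By \eqref{W}, this event has probability at most
$C(2L^de^{-\delta/(4\sigma)})^{n-j}$. For small $\sigma$ we obtain \eqref{descent}.

\medskip
{\bf Step 3}. Choice of the constants. Given $c_n$, put
\[
 y_n=\|Y_n(Q,c_n)\|_p,\qquad z_n=\|Y_n(Q,c_n)\|_{p,n}.
\]
We have $c_m=0$ and $y_m\le z_m\le C\mathsf k$. In Steps 3 and 4 we normalize $\bar a_n=1$ and write
$\ell=L^n$. The matrices $A,B$, their optimizers and the norms $\|\cdot\|_R$ refer to $a_n$.

For a cube $R$ of side $T^2\ell$, let $\chi_R$ be a cut-off function with the symmetries of $R$ and
$|\chi_R|_{R,\ell}\le C$. It vanishes outside $R$ and within distance $3\ell$ of $\partial R$, and it
equals one in $R$ beyond distance $4\ell$. Define a symmetric matrix by
\[
 \xi\cdot\mathsf M_R(c)\xi=\fint_R\chi_R\,(k-c)\,a_n\nabla w_{R,\xi}\cdot\nabla w_{R,\xi}.
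\]
By \eqref{loc},
\begin{equation}\label{Mbound}
 |\mathsf M_R(c)|\le C|A(R)|\max_{Q'\subset R}Y_n(Q',c),\qquad|A(R)|\le\max_{Q'\subset R}X_n(Q').
\end{equation}

Suppose that $R$ is a descendant of the triple of a good cube. Let $\tilde w$ be obtained by gluing the
minimizers with slope $\xi$ on the descendants of side $T\ell$. Since
$A(R)\ge B(R)^{-1}\ge(1+\eta)^{-1}$, we have
$\|\tilde w-w_{R,\xi}\|_R^2=\|\tilde w\|_R^2-\|w_{R,\xi}\|_R^2\le2\eta|\xi|^2$. Hence the part
$R^\partial$ of $R$ within distance $T\ell$ of $\partial R$ satisfies
\begin{equation}\label{layer}
 \fint_R1_{R^\partial}\,a_n|\nabla w_{R,\xi}|^2\le C(\eta+T^{-1})|\xi|^2.
\end{equation}
By \eqref{dec1} with $Y=1$, a cube is good with probability at least $\frac12$. It follows that
$\langle\fint_R\chi_Ra_n|\nabla w_{R,e_1}|^2\rangle\ge\frac14$.

By invariance, $\langle\mathsf M_R(c)\rangle$ is a scalar. So there is a unique number $c_{n+1}$ with
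$\langle\mathsf M_R(c_{n+1})\rangle=0$. By \eqref{Mbound} and the Cauchy--Schwarz inequality,
\begin{equation}\label{dc}
 |c_{n+1}-c_n|\le4|\langle\mathsf M_R(c_n)\rangle|\le Cy_n.
\end{equation}
Replacing $c_n$ by $c_{n+1}$ therefore increases $y_n$ and $z_n$ by at most a factor $C$.

Let $Q$ be an $(n+1)$-cube. With $Q',R,S$ running over the descendants of $3Q$ of sides
$\ell,T^2\ell,T^3\ell$, put
\[
 \hat Y=\max_{Q'}Y_n(Q',c_{n+1}),\qquad
 \hat{\mathsf M}=\max_S\Big|\avg_{R\subset S}\mathsf M_R(c_{n+1})\Big|.
\]
The matrices $\mathsf M_R(c_{n+1})$ are centered, and they split into $2^d$ independent families. The
Marcinkiewicz--Zygmund inequality and \eqref{Mbound} give
\begin{equation}\label{hats}
 \|\hat Y\|_p\le Cy_n,\qquad\|\hat{\mathsf M}\|_p\le C\sqrt p\,T^{-d/2}z_n\le T^{-1/2}z_n.
\end{equation}

\medskip
{\bf Step 4}. Contraction. We claim that if $Q$ is good and $|g_{n+1}|_{3Q,L\ell}\le\delta$, then
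\begin{equation}\label{contr}
 Y_{n+1}(Q,c_{n+1})\le C\delta\hat Y+C\hat{\mathsf M}.
\end{equation}
Write $c=c_{n+1}$. Let $\psi,f,u$ be as in the definition of the left-hand side, and put
$g=f+g_{n+1}$. Then $|g|_{3Q,L\ell}\le2\delta$, the function $u$ is $e^ga_n$-harmonic in $3Q$, and
$\|u\|_{3Q}\le2$.

By the energy estimate, $u$ is within $C\delta$ of the $a_n$-harmonic function with the same boundary
values. We apply Lemma~\ref{Lharm} on $3Q$ to the real and imaginary parts of that function. This gives
a complex field $\xi$ with $|\xi|_{\frac94Q,L\ell}\le C$. Write $\xi_R=\xi(x_R)$. Let $w_R^g$ be the
$e^ga_n$-harmonic function in $R$ with boundary values $\xi_R\cdot x$. It is within $C\delta$ of
$w_{R,\xi_R}$. Thus
\begin{equation}\label{approx}
 \avg_{R\subset\frac94Q}\big(\|u-w_{R,\xi_R}\|_R^2+\|u-w_R^g\|_R^2\big)\le C\delta^2.
\end{equation}
We now modify $\fint_{3Q}\psi(k-c)e^ga_n\nabla u\cdot\nabla u$ four times. Each error is estimated by
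\eqref{loc}, and so carries the factor $\hat Y$.

First, we replace $\psi$ by $\sum_R\psi\chi_R$. We apply \eqref{loc} with $U$ the union of the sets
$R^\partial$ for $R\subset\frac94Q$. By \eqref{layer} and \eqref{approx}, the error is at most
$C(\delta^2+\eta+T^{-1})\hat Y$.

Second, we replace $\psi\chi_R$ by $\psi(x_R)\chi_R$. Since $|\psi-\psi(x_R)|_{R,\ell}\le CT^{-2}$, the
error is at most $CT^{-2}\hat Y$.

Third, we replace $u$ by $w_R^g$ on each $R$. Both functions are $e^ga_n$-harmonic. We apply
\eqref{loc} to their difference and their sum. By \eqref{approx}, the error is at most $C\delta\hat Y$.

Fourth, we replace $g$ on $R$ by one of its values $g_R$. For $z\in\mathbb C$, let $w^z$ be the
$e^{z(g-g_R)}a_n$-harmonic function in $R$ with boundary values $\xi_R\cdot x$. Put
\[
 \Phi(z)=\fint_R\chi_R(k-c)e^{z(g-g_R)}a_n\nabla w^z\cdot\nabla w^z.
\]
For $|z|\le T^2/4$ we have $|z(g-g_R)|\le\delta$ on $R$ and $5\ell[zg]_R\le\delta$. On this disc the
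Dirichlet problem is coercive, so $\Phi$ is holomorphic, and $|\Phi|\le C\hat Y$ by \eqref{loc}. The
Schwarz lemma gives $|\Phi(1)-\Phi(0)|\le CT^{-2}\hat Y$. Note that $w^1=w_R^g$ and that
$\Phi(0)=\xi_R\cdot\mathsf M_R(c)\xi_R$.

We are left with $\avg_R\psi(x_R)e^{g_R}\xi_R\cdot\mathsf M_R(c)\xi_R$. The weights
$\psi(x_R)e^{g_R}\xi_R\otimes\xi_R$ are bounded by $C$, and they vary by at most $C/T$ within each cube
$S$. Since $|\mathsf M_R(c)|\le C\hat Y$, this average is at most $C\hat{\mathsf M}+CT^{-1}\hat Y$. For
$T\ge1/\delta$ we obtain \eqref{contr}.

\medskip
{\bf Step 5}. Conclusion. We apply Step 2 with $a=a_{n+1}$. Flatness of the $(n+1)$-cube $Q$ then means
$|g_{n+1}|_{3Q,L\ell}\le\delta$. By \eqref{dc}, $\|Y_j(Q',c_{n+1})\|_{p,j}\le C\sum_{i=j}^nz_i$. The
product $D_jH_j$ is independent of $(k,g_0,\dots,g_j)$. Hence \eqref{descent}, \eqref{H} and
\eqref{max} give
\[
 \big\|1_{\{Q\text{ not flat}\}}Y_{n+1}(Q,c_{n+1})\big\|_{p,n+1}\le r_n:=\sum_{j=m}^n(C/L)^{n+1-j}z_j.
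\]
If $Q$ is flat and good, we use \eqref{contr} and \eqref{hats}. If it is flat and not good, we use
\eqref{flat} and \eqref{dec1}. This gives the first of the two inequalities
\[
 y_{n+1}\le C\delta y_n+CT^{-1/2}z_n+r_n,\qquad z_{n+1}\le Cy_n+CT^{-1}z_n+r_n.
\]
The second follows from \eqref{flat} and \eqref{dec2}. Put $x_n=y_n+\sqrt\delta z_n$. Choosing first
$\delta$ small and then $T$ large, we get
\[
 x_{n+1}\le\tfrac14x_n+\sum_{j=m}^n16^{-(n+1-j)}x_j.
\]
By induction, $x_n\le2^{-(n-m)}x_m$. By \eqref{dc}, the numbers $c_n$ converge at the same rate to some
$c$. Thus $\|Y_n(Q,c)\|_p\le C\mathsf k2^{-(n-m)}$. Finally, \eqref{flat} and \eqref{descent} transfer
this bound to the fields $a$ in the statement.

\subsection{Proof of Proposition \ref{P3}}

{\bf Step 1}. We claim that if $n\ge m+4$, then
\begin{equation}\label{ode}
 \bar a_n(t)\,\big\langle\big\|(\partial_t+c(t))\G_N(a(t))\big\|\big\rangle\le C_L\mathsf k\,(0.9)^{n-m}.
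\end{equation}
We drop $t$, normalize $\bar a_n=1$, and lift all fields periodically to $\Z^d$. For $j\le n-2$, the
layers up to $j$ have the same law on the triple of a $j$-cube as their non-periodic versions. An
$n$-cube contains a full period, and its volume is at most $C_LN^d$. So \eqref{ms2}, together with the
argument for \eqref{H} with $j=n-2$, shows that $\|\G_N(a)\|$ has $L^p$ norm at most $C_L$. For
$n\le1$ this bound is immediate from \eqref{size}. It does not require $n\ge m+4$.

Let $j=\lfloor(n+m)/2\rfloor$. Choose a partition of unity on $\T_N$ by functions $\chi$ with
$|\chi|_{3Q',L^j}\le C$, each supported in $2Q'$ for a $j$-cube $Q'$, where the cubes $3Q'$ have
bounded overlap. With maxima over these cubes, put
\[
 Y^*=\max Y(Q';a,c),\qquad X^*=\max X(3Q';a),\qquad k^*=\sup_{\T_N}|k-c|.
\]
By Proposition~\ref{P2}, the argument for \eqref{H}, and \eqref{max},
\[
 \|Y^*\|_p\le C_L\mathsf k(1.1)^{n-j}2^{-(j-m)},\quad\|X^*\|_p\le C_L9^{n-j},\quad
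 \|k^*\|_p\le C_L\mathsf k(1.1)^{n-m}.
\]

Let $\varphi$ have zero mean and $\sum_x\varphi^2=1$. Let $u=G\varphi$, so that
$\int a|\nabla u|^2\le N^2\|\G_N(a)\|$. On $3Q'$, write $u=u'+u''$, where $u'$ is $a$-harmonic and
$u''$ vanishes on the boundary. By \eqref{ms2},
\[
 \int_{3Q'}a|\nabla u''|^2\le CL^{2j}X^*\sum_{x\in3Q'}\varphi^2.
\]
We estimate the contribution of $u'$ by $Y^*$, and the remainder by $k^*$. Summing over the partition
gives
\[
 N^{-2}\Big|\int(k-c)a|\nabla u|^2\Big|\le CY^*\|\G_N(a)\|
 +Ck^*\frac{L^j}N\big(X^*\|\G_N(a)\|\big)^{\frac12}.
\]
By \eqref{sens}, the supremum of the left-hand side over $\varphi$ is the operator norm in \eqref{ode}.
H\"older's inequality now gives \eqref{ode}.

\medskip
{\bf Step 2}. Identification of $c$. Keep the layers fixed, and apply Step 1 with a larger index $n'$
in place of $n$, with $N=L^{n'}$ and with no additional field. This does not change $c(t)$ or the
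homogenized coefficient. Integrating \eqref{ode} in $t$ and letting $n'\to\infty$, we find
\begin{equation}\label{ident}
 \big\langle\big\|e^{\int_0^tc}\,\G_N(a(t))-\G_N(a(0))\big\|\big\rangle\to0.
\end{equation}
On the other hand, these media homogenize. Let $F=\phi(x_1/N)e_1$, where $\phi$ is periodic with zero
mean. Then, in probability,
\[
 \max_u\fint_{\T_N}\big(2F\cdot\nabla u-a(t)|\nabla u|^2\big)\to\frac1{\bar a_n(t)}\int_0^1\phi^2.
\]
Suppose first that $F$ is constant on the descendants $R$ of a fixed depth. The upper bound then comes
from the definition of $B(R)$, and the lower bound from gluing the minimizers with slopes
$F/\bar a_n(t)$. Here $A(R)\to\bar a_n(t)$ and $B(R)\to1/\bar a_n(t)$, by Lemma~\ref{Lunif} and the law
of large numbers. By \eqref{ms1}, the convergence extends to $\phi=\cos(2\pi\,\cdot)$, sampled at the
midpoints of the edges. In that case the maximum is the quadratic form of $\G_N(a(t))$ at the bounded
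function $N\nabla^*F$. Comparison with \eqref{ident} proves \eqref{P3a}.

By \eqref{P3a}, the left-hand side of \eqref{ode} is
$\langle\|\partial_t(\bar a_n(t)\G_N(a(t)))\|\rangle$. Integration gives \eqref{P3b} for $n\ge m+4$.
For $n<m+4$, it follows from the bound on $\|\G_N\|$ in Step 1.

\subsection{Proof of Theorem \ref{T3}}\label{ss:T3}

Let $L^{n-1}<N\le L^n$ and $L^{l-1}<s\le L^l$. We remove the layers $m=0,1,\dots,l$ of the model in
this order, the last one only up to the scale $s$. At each stage, let $k$ be the part being removed,
and interpolate by multiplying it by $t\in[0,1]$. By Lemma~\ref{Ladm}, Proposition~\ref{P3} applies
with $\mathsf k\le C$. The errors \eqref{P3b} add up to at most $C_L(s/N)^\alpha$, where
$L^{-\alpha}=0.9$.

The periodic layers contain spatial means, which are absent from $h_N$. So we have shown
\[
 \big\langle\big\|e^{-\gamma\mu}\bar a^N\G_N(a^N)-e^{-\gamma\mu'}\bar a^{s,N}\G_N(a^{s,N})\big\|\big\rangle
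 \le C_L(s/N)^\alpha,
\]
where the centered Gaussian pair $(\mu,\mu')$ is independent of the two operators. By \eqref{Ct}, its
variances are at most $CK$, and they differ by at most $CK(s/N)^d$. Integrating out $(\mu,\mu')$ gives
\eqref{T3a}.

By \eqref{P3a}, $\log(\bar a^N/\bar a^{s,N})$ is the sum over the stages of $\int_0^1c(t)dt$. Replacing
$N$ by $N'$ does not affect the layers below $n$, and hence does not affect $c_n$. By
Proposition~\ref{P2}, it changes the constant $c(t)$ of stage $m$ by at most $C_L2^{-(n-m)}$. Summing
over $m\le l$ gives \eqref{T3b}.

\subsection{Proof of Theorem \ref{T1}}\label{ss:T1}

In this subsection and the next, constants may also depend on $K$.

\medskip
{\bf Step 1}. A fixed cut-off. We use the classical convergence of finite difference schemes: if the
rescaled coefficients converge uniformly to a continuous positive function, then $\G_N$ converges in
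norm, and the matrices $A,B$ of cubes converge, to their continuum counterparts.

Fix $0<\varepsilon<1\le\rho$. The Gaussian field with covariance
$\int_{\varepsilon N}^{\rho N}C_t\frac{dt}t$, rescaled by $N$, converges in law locally uniformly.
Indeed, its covariance converges by Definition~\ref{D1}, and its local Lipschitz norms have uniform
Gaussian tails, as in the proof of Lemma~\ref{Ladm}. Hence $\langle A\rangle$ and $\langle B\rangle$
converge on cubes whose side is asymptotically a fixed multiple of $N$. Lemma~\ref{Lunif} applies with
$\ell$ comparable to $\rho N$ and with $\Lambda$ independent of $N$. Together with \eqref{abar}, which
also holds in the continuum, this gives
\begin{equation}\label{abarconv}
 \bar a^{\varepsilon N,\rho N}\to\bar a_{\rm c}(\varepsilon,\rho).
\end{equation}

{\bf Step 2}. Convergence. Conditioning mode by mode, we can write
$h_N^{\varepsilon N}=P_Nh_N+\zeta_N$. Here $P_N$ is a Fourier multiplier and $\zeta_N$ is a Gaussian
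field independent of $h_N$ and $b$. Likewise $h^\varepsilon=Ph+\zeta$. For each fixed mode, the
multipliers and the variances converge. We realize the fields $\zeta_N,\zeta$ on an auxiliary space,
in such a way that their Fourier coefficients converge. The Lipschitz norms are tight, so
$h_N^{\varepsilon N}\to h^\varepsilon$ uniformly, in probability. By Step 1,
\[
 \bar a^{\varepsilon N,N}\G_N(a^{\varepsilon N,N})\to
 \bar a_{\rm c}(\varepsilon,1)\G(e^{\gamma h^\varepsilon})\quad\text{in probability}.
\]
Since $\varepsilon$ is arbitrary, \eqref{T3a} shows that $\bar a^N\G_N(a^N)$ is Cauchy in probability.
By Fatou's lemma, its limit satisfies \eqref{contrate}. The field $\zeta$ is independent of $h$ and of
the limit. By Fubini's theorem we may therefore fix its value in \eqref{contrate}. Hence the limit is a
measurable function of $h$. This proves (i).

\medskip
{\bf Step 3}. Universality. By \eqref{contrate}, $\G_\gamma$ depends only on the profile. Let
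$\cC_1,\cC_2$ be two profiles. The families $C_t(x)=\cC_i(x/t)$ satisfy Definition~\ref{D1} with
constant $C(d)K$, and we choose $\gamma_0$ accordingly. For every $x\in\Z^d\setminus\{0\}$,
\[
 \int_1^\infty(\cC_1-\cC_2)(x/t)\frac{dt}t=\int_0^1(\cC_1-\cC_2)(re_1)\frac{dr}r.
\]
The right-hand side does not depend on $x$, and it is bounded by $C(d)K$. So the two spectral densities
differ by a constant. For suitable values of $v$, both families thus describe the same field $h_N$.
The two limits are nonzero by Step 4, so they differ by a deterministic factor.

\medskip
{\bf Step 4}. Non-degeneracy. Let $\phi$ be smooth and supported in the open unit cube. Fix a large
integer $i$. Glue the minimizers $w_{R,e_1},\dots,w_{R,e_d}$ for $a^N$ over a grid of $(n-i)$-cubes.
This gives a map $w$ with $|w(x)-x|\le CL^{n-i}$, by the maximum principle. So $u=\phi(w/N)$ is
uniformly within $C(\phi)L^{1-i}$ of $\phi$. For $\varphi\in L^2(\T)$ of zero mean, the Cauchy--Schwarz
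inequality gives
\begin{equation}\label{lower}
 (\varphi,u)^2\le E_N\,\big(\varphi,\bar a^N\G_N(a^N)\varphi\big),\qquad
 E_N=\frac{N^{2-d}}{\bar a^N}\int a^N|\nabla u|^2.
\end{equation}
By the chain rule and \eqref{H}, $\langle E_N\rangle\le C(\phi,i)$. Pass to a subsequence along which
the operators converge almost surely. By Fatou's lemma, almost surely $\liminf E_N<\infty$ for all
large $i$ and all $\phi$ in a countable dense set. On this event, $\G_\gamma(h)\varphi=0$ implies
$(\varphi,\phi)=0$ for all these $\phi$. Hence $\varphi=0$.

Finally, let $f=2\cos2\pi x_1$. Take smooth nonzero functions $\varphi_+$ and $\varphi_-$ of zero mean,
supported in small cubes near $\{x_1=0\}$ and $\{x_1=\frac12\}$. Consider the ratio
$\mathcal R_N=(\varphi_+,\G_N\varphi_+)/(\varphi_-,\G_N\varphi_-)$. It converges in probability to a
positive limit. Now replace $h_N$ by $h_N+\tau f$ with $\tau>0$. We bound the numerator by \eqref{ms2},
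on a triadic cube where $f\ge1$. We bound the denominator by \eqref{lower}, with $\phi=\varphi_-$. This
gives $\mathcal R_N\le e^{-2\gamma\tau}\Xi_N$, where $\Xi_N$ is tight and does not depend on $\tau$.
For fixed $\tau$, the Cameron--Martin density of the shift is bounded in $L^2$, uniformly in $N$.
Therefore the limiting ratio is arbitrarily small with positive probability. In particular it is not
deterministic, which proves (iii).

\subsection{Proof of Corollaries \ref{C1} and \ref{C2}}\label{ss:C}

{\sc Proof of Corollary \ref{C1}.}

{\bf Step 1}. Regular variation. By \eqref{T3b} and \eqref{abarconv}, for every $\rho\ge1$,
\begin{equation}\label{regvar}
 \limsup_{N\to\infty}\Big|\log\frac{\bar a^{\rho N}}{\bar a^N}
 -\log\frac{\bar a_{\rm c}(\varepsilon,\rho)}{\bar a_{\rm c}(\varepsilon,1)}\Big|\le C\varepsilon^\alpha.
\end{equation}
Thus $\bar a^{\rho N}/\bar a^N$ converges. Its limit is positive, measurable and multiplicative in
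$\rho$, so it equals $\rho^\kappa$. By \eqref{regvar}, $\kappa$ depends on the model only through the
profile. It does not depend on the profile either, since the two normalizations in Step 3 of
Subsection~\ref{ss:T1} have a convergent ratio.

\medskip
{\bf Step 2}. Expansion. Let $g$ be the isotropic Gaussian field defining
$\bar a_{\rm c}=\bar a_{\rm c}(\varepsilon,\rho)$. Its variance is
$V=\gamma^2\log(\rho/\varepsilon)$. Decompose $ge_1=F+J$ into centered stationary potential and
solenoidal fields. By isotropy,
\[
 \langle|F|^2\rangle e_1=\langle gF\rangle=V_1e_1,\qquad\langle|J|^2\rangle e_1=\langle gJ\rangle=V_2e_1,
\]
where $V_1=V/d$ and $V_2=V-V_1$. The Dirichlet and Thomson principles for the homogenized coefficient
\cite{JKO}, and Gaussian integration, give
\begin{align*}
 \bar a_{\rm c}&\le\langle e^g|e_1-F|^2\rangle=e^{V/2}(1-V_1+V_1^2),\\
 1/\bar a_{\rm c}&\le\langle e^{-g}|e_1+J|^2\rangle=e^{V/2}(1-V_2+V_2^2).
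\end{align*}
Hence $|\log\bar a_{\rm c}-(\frac12-\frac1d)V|\le V^2$. Now use \eqref{regvar} with $\rho=2$ and
$\varepsilon=\gamma^{4/\alpha}$.

\medskip
{\bf Step 3}. The planar case. Let $s=\sqrt N$, and let $a=\exp\sum_{j\le n}g_j$ be the field on $\Z^2$
that defines $\bar a^{s,N}$. Let $a^*$ be the dual network, translated back to $\Z^2$; a dual edge has
the reciprocal conductance of the edge it crosses. A rotation by a right angle exchanges the Dirichlet
and Thomson principles. So the homogenized coefficient of $a^*$ is $1/\bar a^{s,N}$. This is the
Keller--Dykhne duality, see \cite{JKO}.

Let $k_j(e)$ be the oscillation of $g_j$ over the edges within distance $2$ of $e$, and let
$k=\sum_jk_j$. Then $e^{-k}/a\le a^*\le e^k/a$. Moreover, $(1/a,k)$ has the same law as $(a,k)$. For
$|t|\le1$ the layers $g_j+tk_j$ are admissible, after decreasing $\gamma_0$. The field $k$ is a
perturbation of level $n$, with
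\[
 \mathsf k\le C\sum_{j:\,L^j>s}L^{-j}(1.1)^{n-j}\le CN^{-1/4}.
\]
By \eqref{P3a} and Proposition~\ref{P2}, the factors $e^{\pm k}$ change the logarithm of the
homogenized coefficient by at most $CN^{-1/4}$. By monotonicity, $|\log\bar a^{s,N}|\le CN^{-1/4}$. The
same bound holds for $\bar a^{s,N'}$ if $N\le N'\le2N$. Now \eqref{T3b} gives
\[
 |\log\bar a^{N'}-\log\bar a^N|\le C(N^{-1/4}+N^{-\alpha/2}).
\]
This is summable over dyadic $N$, so $\log\bar a^N$ converges.

\medskip
{\sc Proof of Corollary \ref{C2}.}
On functions of zero mean, the semigroup of the walk at time $t>0$ is $\phi_t(\bar a^N\G_N(a^N))$,
where $\phi_t(r)=e^{-t/r}$ and $\phi_t(0)=0$. Since $\phi_t$ is continuous, these operators converge in
norm, in probability. The limit is a symmetric Markov semigroup, and it is strongly continuous by
Theorem~\ref{T1}(iii). The finite-dimensional distributions are integrals of products of these
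operators and of multiplications by continuous functions. Hence they converge.

\subsection{Proof of Theorem \ref{T2}}\label{ss:T2}

We may assume $\beta\le1$. Choose $\nu\ge4d/\beta$. The quantity
$\Pi(e,e')=\sqrt{a(e)a(e')}\nabla\nabla G(e,e')$ is the kernel of an orthogonal projection, so
$|\Pi|\le1$. It is unchanged when $a$ is multiplied by a constant. We may therefore let $a$ be the
exponential of the sum of the periodic layers. In this subsection, $n$ is the largest integer with
$10dL^{n+1}\le\operatorname{dist}(e,e')$, and we may assume $n\ge1$. Let $Q_j$ be the $j$-cube centered
at an endpoint $x$ of $e$. The layers up to $n$ have their non-periodic law on $3Q_n$.

\medskip
{\bf Step 1}. One scale. Let $u$ be $a$-harmonic in $3Q_n$, and put $E_j=\fint_{3Q_j}a|\nabla u|^2$.
Trivially $E_j\le L^dE_{j+1}$. We claim that
\begin{equation}\label{onescale}
 E_j\le L^{\beta/2}E_{j+1}\qquad\text{if $Q_{j+1}$ is good and flat}.
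\end{equation}
In that case, $a$ agrees on $3Q_{j+1}$ with a multiple of $a_j$, up to a factor $1+O(\delta)$. Let
$R\subset3Q_{j+1}$ be a concentric triadic cube of side at least $T^3L^j$. Let $r\le\frac13$ be a power
of $3$ with $r\ge T^{-1}$. We compare $u$ with the $a_j$-harmonic function that has the same values on
$\partial R$. Lemma~\ref{Lharm}, with descendants of side $TL^j$, then gives
\[
 \|u\|_{rR}^2\le C(1+r^{-d}\delta^2)\|u\|_R^2.
\]
We fix $r$ with $2C\le r^{-\beta/4}$, and afterwards require $\delta^2\le r^d$. We iterate until the
side drops below $T^3L^j$, and then use the trivial bound. This gives
$E_j\le CL^{\beta/4}T^{3d}E_{j+1}$. Since $L^{\beta/4}\ge T^{4d}$, we obtain \eqref{onescale}.

\medskip
{\bf Step 2}. The exceptional scales. Let $\mathsf b_j$ be the number of cubes among $Q_1,\dots,Q_j$
that are not good. Let $\mathsf f$ be the number of cubes among $Q_1,\dots,Q_n$ that are not flat. By
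Step 1, $E_0\le\Theta E_n$ with $\Theta=L^{\beta n/2+d\mathsf b_n+d\mathsf f}$.

The variable $P_j=T^{\mathsf b_j/4}$ depends only on the layers below $j$ in $3Q_j$. By \eqref{dec1}
and \eqref{dec2},
\[
 \|P_{j+1}\|_p\le\|P_j\|_p+CT^{-1/4}\|P_j\|_{p,j},\qquad
 \|P_{j+1}\|_{p,j+1}\le CT^{1/4}\|P_j\|_p+C\|P_j\|_{p,j}.
\]
So $\|P_j\|_p+T^{-1/4}\|P_j\|_{p,j}$ grows by at most a factor $C$ in each step, and
$\|P_n\|_p\le C^{n+1}$. Now $L^{d\mathsf b_n}=P_n^{16d\nu}$. For large $T$ we have $p\ge32d\nu q$, and
therefore $\|L^{d\mathsf b_n}\|_{2q}\le C_LL^{\beta n/4}$.

By \eqref{count}, $\mathsf f\le2W_{0,n}(x)/\delta$. For small $\sigma$, \eqref{W} then gives
$\|L^{d\mathsf f}\|_{2q}\le2^{n+1}\le2L^{\beta n/4}$. Altogether, $\|\Theta\|_q\le C_LL^{\beta n}$.

\medskip
{\bf Step 3}. Duality. Define $Q_n'$ and $\Theta'$ in the same way for $e'$. Let $F$ be supported on
the edges that meet $3Q_n'$. Then $\Pi F=\sqrt a\,\nabla u$ for a function $u$ that is $a$-harmonic in
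$3Q_n$. Hence $|\Pi F(e)|^2\le C\Theta L^{-dn}\sum F^2$. By duality,
\[
 \sum_{e''\text{ meeting }3Q_n'}\Pi(e,e'')^2\le C\Theta L^{-dn}.
\]
In turn, $\Pi(e,\cdot)=\sqrt a\,\nabla u'$ for a function $u'$ that is $a$-harmonic in $3Q_n'$.
Therefore $\Pi(e,e')^2\le C\Theta\Theta'L^{-2dn}$. By Step 2, $\|\Pi(e,e')\|_q\le C_LL^{(\beta-d)n}$,
which is the assertion.

\end{document}
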